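\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}

\newcommand\R{{\mathbb R}}
\newcommand\Ei{{\rm E}_1}
\def\GG{{\mathcal G}}
\def\LL{{\mathcal L}}
\def\MM{{\mathcal M}}
\def\QQ{{\mathcal Q}}
\def\RR{{\mathcal R}}
\def\TT{{\mathcal T}}
\def\eps{{\varepsilon}}
\def\bA{\bar A}
\newcommand{\jp}[1]{\langle #1\rangle}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}

\begin{document}

\title[End losses for the Landau--Coulomb equation]
{Pastukhov's end-loss law for the nonlinear Landau--Coulomb equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spatially homogeneous Landau--Coulomb equation with absorption on the loss hyperboloid of a magnetic mirror plugged by a potential barrier. For every smooth, even and compactly supported initial datum, and every high enough barrier, we prove that the solution is global and that, after an initial layer, the particle flux follows Pastukhov's law uniformly in time. We compute the exact constant in this law, which differs from the Pastukhov--Cohen value for every mirror ratio, and its first correction. We deduce that the plasma cools logarithmically in time.
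\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Model and main result}
This paper is concerned with the rate at which Coulomb collisions drive particles out of a magnetic mirror. In the square-well description of a mirror with ratio $R>1$ and potential barrier $\Phi>0$, a particle with velocity $v=(v_\perp,v_3)\in\R^3$ is trapped when $v$ belongs to
$$
\Omega_\Phi:=\{v\in\R^3;\ |v|^2-R|v_\perp|^2<2\Phi\},
$$
and is lost at once otherwise. The density $f=f(t,v)$ of trapped particles solves
\begin{equation}\label{eq:main}
\partial_tf=Q(f,f)\ \text{ in }\Omega_\Phi,\qquad f=0\ \text{ in }\R^3\setminus\Omega_\Phi,\qquad f(0)=f_0 .
\end{equation}
Here $Q$ is the Landau--Coulomb operator
$$
Q(g,f)=\nabla\cdot\big(A[g]\nabla f-b[g]f\big)=A[g]:\nabla^2f+8\pi gf,
$$
$$
A[g]=a*g,\qquad b[g]=\nabla\cdot A[g],\qquad a(z)=\frac1{|z|}\Big(I-\frac{z\otimes z}{|z|^2}\Big).
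$$
Trapped particles bounce between the two ends, so it is natural to consider even densities. We always assume
\begin{equation}\label{eq:f0}
0\le f_0\in C_c^\infty(\R^3),\quad f_0(-v)=f_0(v),\quad \int f_0=1,\quad \int|v|^2f_0=3,
\end{equation}
the last two conditions being a choice of units. The mass $N(t)$ and the temperature $T(t)$ are defined by $N=\int f$ and $3NT=\int|v|^2f$.

In 1974 Pastukhov \cite{Pa} predicted that, when $\xi=\Phi/T$ is large, the confinement time is a constant multiple of $\xi e^{\xi}$ collision times. His law was adapted to ions, which is the case described by \eqref{eq:main}, in \cite{CR,CRCM}, and it has become the standard estimate of end losses in mirror machines. Its derivations replace the collision operator by a linear one with a Maxwellian background, assume a steady state, and solve the resulting problem approximately. Different approximations lead to different constants.

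Our aim is to prove the law for the nonlinear equation \eqref{eq:main} and to determine the constant. We set $\Ei(p):=\int_p^\infty e^{-z}z^{-1}dz$ and
\begin{equation}\label{eq:const}
\eps:=\frac1R,\qquad \GG:=e^{\eps}\,\Ei(\eps),\qquad
c_1:=-\frac32-\frac{3\eps}2-\eps^2+\frac{\eps^3}3+\frac{1+4\eps-\eps^2}{3\GG}.
\end{equation}

\begin{theo}\label{theo:main}
Let $R>1$ and let $f_0$ satisfy \eqref{eq:f0}. There exists $\Phi_0=\Phi_0(R,f_0)$ such that the following holds for every $\Phi\ge\Phi_0$.

(1) Equation \eqref{eq:main} has a unique global classical solution. The functions $N$ and $T$ are nonincreasing, and $N_\infty:=\lim_{t\to\infty}N(t)\ge1-\frac3{2\Phi}$.

(2) For every $t\ge\Phi^2$, with $\xi=\Phi/T(t)$,
\begin{align}
-\frac{dN}{dt}&=\sqrt{\frac2\pi}\,\frac{N^2}{T^{3/2}}\,\frac{e^{-\xi}}{\GG\,\xi}\Big(1+\frac{c_1}\xi+O(\xi^{-2})\Big),\label{eq:rate}\\
\frac d{dt}\Big(\frac32NT\Big)&=\big(\Phi+T+O(T\xi^{-1})\big)\,\frac{dN}{dt}.\label{eq:energy}
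\end{align}
The implied constants depend only on $R$.

(3) As $t\to\infty$,
$$
\frac\Phi{T(t)}=\log t+\frac52\log\log t+\log\Big(\frac23\sqrt{\frac2\pi}\,\frac{N_\infty}{\GG\,\Phi^{3/2}}\Big)+o(1).
$$
\end{theo}

The datum is not assumed to be close to a Maxwellian, and \eqref{eq:rate} holds at each time, without averaging.

\subsection{Method of proof}
We regard \eqref{eq:main} as a singular perturbation of the equation in the whole space, which corresponds to $\xi=\infty$. The perturbation is a measure carried by a distant surface, so it is small only in a weak sense. Moreover it acts forever, and it drives $T$ to $0$.

On a fixed time interval, $f$ follows the solution in the whole space, and thus comes close to a Maxwellian. To keep it there, we split velocity space in two. In the bulk, the entropy of a truncation of $f$ gives smallness in $L^1$, and parabolic regularization turns this into uniform smallness. The tail is controlled by a barrier with two terms: a Gaussian which follows the current temperature, and a remainder which accounts for particles too fast to have noticed the cooling.

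These estimates have polynomial accuracy in $1/\xi$, while the flux is exponentially small. They suffice because the equation for the ratio of $f$ to the Maxwellian has a maximum principle, through which errors in the coefficients produce only \emph{relative} errors in the flux. We are left with a linear stationary problem. Near the tips of the hyperboloid, its solution is approximated by an explicit function of a parabolic coordinate, and Green's formula gives the flux with twice the order of accuracy of that approximation.

\subsection{Comments and possible extensions}
~\\
\noindent{\sl Earlier work on end losses.}
The method of images of \cite{Pa} was corrected and extended by Cohen, Rensink, Cutler and Mirin \cite{CRCM} and refined by Najmabadi, Conn and Cohen \cite{NCC}. Variational approximations are due to Chernin and Rosenbluth \cite{CR}, Catto and Bernstein \cite{CB}, Catto and Li \cite{CL} and Khudik \cite{Kh}. We refer to \cite{Ro} for a recent account and to \cite{GTP} for a comparison of competing formulas with kinetic simulations. These analyses are formal and concern linear models. To our knowledge, the law had not been proved even for such a model, and no global existence result was available for \eqref{eq:main}.

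\medskip\noindent{\sl The constant.}
At leading order, the Pastukhov--Cohen formula for ions is \eqref{eq:rate} with $\GG$ replaced by
$$
\GG_{PC}=w\log\frac{w+1}{w-1},\qquad w=\sqrt{1+2/R}.
$$
Since $\GG<\log(1+R)<\GG_{PC}$, it overestimates the confinement time in the high barrier limit for every $R>1$. For $R=10$ one finds $\GG\simeq2.01$ and $\GG_{PC}\simeq3.38$. As $R\to\infty$, the difference $\GG_{PC}-\GG$ tends to $\log2$ plus Euler's constant, about $1.27$, whereas \cite{NCC} subtracts $0.84$. The variational formulas of \cite{CB,CL,Kh} may contain $\GG$ as a formal limit. We have not compared them term by term, and we claim no priority for that formal value.

\medskip\noindent{\sl Tools.}
We rely on the global regularity theorem of Guillen and Silvestre \cite{GS}, the convergence result of Golding, Gualdani and Loher \cite{GGL}, and the entropy dissipation estimate of Carrapatoso, Desvillettes and He \cite{CDH}. Gaussian barriers for the Landau equation appear in \cite{CSS}. The profile of Section~\ref{sec:lin} is Ivantsov's solution for a growing needle crystal \cite{Iv}. Obtaining bounds uniform in a singular parameter from the stability of the limit equation, with a perturbation which is small in a weak norm and a regularization step which makes up for the loss, is a technique of \cite{MM,MT}. We carry it out with entropy and barriers in place of resolvents.

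\medskip\noindent{\sl What is not covered.}
We treat one species in a square well, with $R$ fixed. For electrons one must add scattering on ions. Formally this only changes the prefactor and the value of $\eps$, but the additional operator is singular at $v=0$ and we do not prove that extension. The threshold $\Phi_0$ and the waiting time $\Phi^2$ are not optimized.

\subsection{Outline of the paper}
Section~\ref{sec:cauchy} constructs the solution and brings it close to a Maxwellian. Section~\ref{sec:unif} contains the estimates which are uniform in time. Section~\ref{sec:lin} solves the linear problem, and Section~\ref{sec:flux} completes the proof of Theorem~\ref{theo:main}.

\subsection{Notations}
We write $\jp v=(1+|v|^2)^{1/2}$, $\|h\|_{L^\infty_k}=\sup\jp v^k|h|$, $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $\bA=A[\mu]$. The ball of radius $\rho$ centered at $0$ is $B_\rho$, and $\nu$ is the outer unit normal. A classical solution in a domain $\Omega$ is a nonnegative $C^{1,2}$ function on $[0,t^*)\times\overline\Omega$, extended by $0$, such that $f$, $\nabla f$ and $\nabla^2f$ decay faster than any power of $|v|$, locally uniformly in time. The constants $C,c>0$ may depend on $R$, but never on $\Phi$ unless we are discussing a fixed Cauchy problem. We write $\approx$ for two-sided bounds with such constants.

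\section{From the whole space to the mirror}\label{sec:cauchy}

Here we show that the solution exists long enough to approach $\mu$.

\begin{theo}\label{theo:entry}
For $\Phi$ large, \eqref{eq:main} has a unique maximal classical solution, defined on some interval $[0,t^*)$. Given $k\ge6$ and $\delta>0$, there exist $t_1\ge3$ and $\gamma\in(0,\frac1{100}]$ such that, for all large $\Phi$, we have $t^*>t_1$,
$$
\|f(t)-\mu\|_{L^\infty_k}\le\delta\quad\text{for } t\in[t_1-2,t_1],
$$
and
$$
f(t_1,v)\le\mu(v)+\delta\,(1+|v|^3)^{-k}\exp\big(-\gamma(1+|v|^3)^{2/3}\big).
$$
\end{theo}

\subsection{Bounds on the coefficients}
Since $a=\nabla^2|z|$, we have $\bA=\nabla^2(|\cdot|*\mu)$. With $r=|v|$,
$$
|\cdot|*\mu=(r+r^{-1})\,{\rm erf}(r/\sqrt2)+\sqrt{2/\pi}\,e^{-r^2/2}.
$$
Hence the eigenvalues of $\bA$ along $v$ and on $v^\perp$ are, for $r\ge1$,
\begin{equation}\label{eq:eigen}
\lambda_\parallel=2r^{-3}+O(e^{-r^2/4}),\qquad\lambda_\perp=r^{-1}-r^{-3}+O(e^{-r^2/4}),
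\end{equation}
and these expansions can be differentiated. In particular,
\begin{equation}\label{eq:Abar}
\bA e\cdot e\approx\jp v^{-3}(1+|v\times e|^2)\qquad\text{for }|e|=1 .
\end{equation}

\begin{lem}\label{lem:coef}
We have $\pm A[h]\le C\|h\|_{L^\infty_6}\bA$, as well as
$$
|A[h]|\le C\|h\|_{L^1}^{2/3}\|h\|_{L^\infty}^{1/3},\qquad |b[h]|\le C(\|h\|_{L^1}+\|h\|_{L^\infty}).
$$
If $g\ge0$, $\|g\|_{L^\infty_6}\le K$ and $\int g\ge1/4$, then $A[g]\ge c_K\bA$.
\end{lem}

\begin{proof}
The displayed bounds follow from $|a(z)|\le C|z|^{-1}$ and $|\nabla\cdot a(z)|\le C|z|^{-2}$. For the other two we use
$$
a(v-w)e\cdot e=|(v-w)\times e|^2\,|v-w|^{-3}.
$$
For $|v|\ge1$ and $|w|\le|v|/2$ this is at most $C|v|^{-3}(|v\times e|^2+|w|^2)$. The region $|w|\ge|v|/2$ contributes $O(|v|^{-4})$ against $\jp w^{-6}$. With \eqref{eq:Abar}, this gives the upper bound.

For the lower bound, there are $\rho,\rho'>0$, depending on $K$, such that $g$ has mass at least $1/8$ in the part of $B_\rho$ lying at distance at least $\rho'$ from the line $v+\R e$. On this set $|(v-w)\times e|\ge c_K(1+|v\times e|)$ and $|v-w|\le C_K\jp v$.
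\end{proof}

\subsection{Local regularity with polynomial loss}

\begin{lem}\label{lem:reg}
Let $\Omega=\R^3$ or $\Omega=\Omega_\Phi$ with $\Phi\ge1$. Let $v_0\in\overline\Omega$ and
$$
\QQ=(t_0-1,t_0]\times\{v\in\Omega;\ |v-v_0|<\jp{v_0}^{-1}\}.
$$
Suppose that $z$ vanishes on $\partial\Omega$ and solves
$$
\partial_tz=A:\nabla^2z+V\cdot\nabla z+V_0z+h\quad\text{in }\QQ,
$$
where $K^{-1}\bA\le A\le K\bA$ and $|V|+|V_0|\le K\jp v$. There are $C,m,\alpha>0$, depending only on $K$ and $R$, such that $C\jp{v_0}^m\sup_\QQ(|z|+|h|)$ bounds

(a) the $C^\alpha$ norm of $z$ on the cylinder of half the size;

(b) $|\nabla z(t_0,v_0)|$, if $v_0\in\partial\Omega$;

(c) $(|\nabla z|+|\nabla^2z|)(t_0,v_0)$, if $h=0$ and the coefficients have H\"older norms at most $K\jp{v_0}$. In this case $C$ and $m$ also depend on the H\"older exponent.
\end{lem}

\begin{proof}
Put $v=v_0+\rho\bA(v_0)^{1/2}v'$ and $t=t_0+\rho^2t'$, with $\rho=c\jp{v_0}^{-m'}$. By \eqref{eq:Abar}, $\bA(v)\approx\bA(v_0)$ for $|v-v_0|\le1$, so the new equation is uniformly parabolic in the unit cylinder. The surfaces $\partial\Omega_\Phi=\sqrt\Phi\,\partial\Omega_1$ are uniformly smooth. For $m'$ large, the new boundary is therefore uniformly $C^3$ and the new lower order coefficients are bounded. In case (c), the new coefficients also have bounded H\"older norms.

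The three claims are now the Krylov--Safonov estimate, the barrier estimate for the gradient at the boundary, and the Schauder estimate \cite{Li}. Returning to the original variables, and covering by small cylinders for (a), costs a power of $\jp{v_0}$.
\end{proof}

For a datum in $C_c^\infty(\Omega)$, the same argument applies up to the initial time, with a norm of the datum added to the bound.

\subsection{The Cauchy problem}
For a classical solution of \eqref{eq:main}, set $j:=-A[f]\nabla f\cdot\nu\ge0$ on $\partial\Omega_\Phi$. The extension of $f$ by $0$ is Lipschitz. The usual symmetrization and the identity $a(z)z=0$ therefore give
\begin{equation}\label{eq:balance}
\frac{dN}{dt}=-\int_{\partial\Omega_\Phi}j,\qquad \frac d{dt}\Big(\frac32NT\Big)=-\int_{\partial\Omega_\Phi}\frac{|v|^2}2\,j .
\end{equation}
As $|v|^2/2\ge\Phi$ on the boundary, we deduce for $\Phi\ge3$ that
\begin{equation}\label{eq:NT}
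N\text{ and }T\text{ are nonincreasing},\qquad N\ge1-\frac3{2\Phi}\ge\frac12 .
\end{equation}

\begin{prop}\label{prop:cauchy}
Let $\Omega=\R^3$, or $\Omega=\Omega_\Phi$ with $\Phi\ge3$ and ${\rm supp}f_0\subset\Omega$. There is a unique maximal classical solution. It is even, and positive in $\Omega$ for $t>0$. If $t^*<\infty$, then $\|f\|_{L^\infty_6}$ is unbounded on $[0,t^*)$. If $\|f\|_{L^\infty_6}\le K$ on $[0,\tau]$, then $f\le C(K,\tau,f_0)\,e^{-|v|^2}$ on $[0,\tau]$.
\end{prop}

\begin{proof}
\noindent{\it Step 1: existence.} Fix $K$ and $\tau$. For $g\ge0$, put
$$
g_K=\min(g,K\jp v^{-6}),\qquad \TT g=g_K+\Big(\frac14-\int g_K\Big)_+\mu .
$$
By Lemma~\ref{lem:coef}, $A[\TT g]\approx\bA$ with constants depending only on $K$. For $g$ H\"older continuous with Gaussian decay, we solve the linear Dirichlet problem
$$
\partial_tf=A[\TT g]:\nabla^2f+8\pi(\TT g)f,\qquad f(0)=f_0,
$$
by exhausting $\Omega$ with bounded domains. Since $\bA v\cdot v$ is bounded, the maximum principle gives $0\le f\le Ce^{Ct-|v|^2}$. Lemma~\ref{lem:reg}(a) then gives a global H\"older bound.

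These two bounds do not depend on $g$. They define a convex compact subset of $C_b([0,\tau]\times\R^3)$, which the map $g\mapsto f$ sends into itself. The map is continuous, by compactness and uniqueness for the linear problem. Schauder's theorem provides a fixed point, whose derivatives decay rapidly by Lemma~\ref{lem:reg}(c). By \eqref{eq:NT}, or by conservation of mass if $\Omega=\R^3$, it solves the true equation as long as $\|f\|_{L^\infty_6}<K$.

\smallskip\noindent{\it Step 2: stability.} Let $g$ be a classical solution with the same datum, in $\Omega$ or in $\R^3$. Then $h=f-g$ satisfies in $\Omega$
$$
\partial_th=A[f]:\nabla^2h+8\pi(f+g)h+A[h]:\nabla^2g .
$$
Let $k\ge6$. We have $|\nabla^2\jp v^{-k}|\le C\jp v^{-k}$ and $|A[h]|\le C\|h\|_{L^\infty_k}$. The maximum principle and Gronwall's lemma yield
\begin{equation}\label{eq:stab}
\sup_{t\le\tau}\|f-g\|_{L^\infty_k}\le C\sup_{t\le\tau}\ \sup_{v\notin\Omega}\jp v^kg(t,v),
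\end{equation}
where $C$ depends only on $k$, $\tau$, $g$ and $\sup_{t\le\tau}\|f\|_{L^\infty_6}$.

This proves uniqueness, hence evenness. Letting $K,\tau\to\infty$ in Step 1 gives the continuation criterion. Positivity follows from the strong maximum principle.
\end{proof}

\subsection{Approach to the Maxwellian}
We use the following known result, which combines \cite[Theorem~1.2]{GS} and \cite[Corollary~0.5]{GGL}. It applies because \eqref{eq:f0} implies that $f_0$ has finite Fisher information.

\smallskip\noindent
{\it The Landau--Coulomb equation in $\R^3$ with datum $f_0$ has a unique global classical solution $g$. It is bounded, and $\|g(t)-\mu\|_{L^\infty}\le C\exp(-ct^{\beta})$ for some $C,c,\beta>0$.}

\begin{proof}[Proof of Theorem~\ref{theo:entry}]
The matrix $A[g]$ is bounded, and $8\pi g\le C/(1+t)$ in the region $|v|^2\ge1+t$. For any $l$, and for $l'$ large, the function $C(1+t)^{l'}(1+t+|v|^2)^{-l}$ is therefore a supersolution in that region. It dominates $g$ initially and in the complementary region. Thus every norm $\|g(t)\|_{L^\infty_{2l}}$ grows at most polynomially. In particular $g$ is the solution of Proposition~\ref{prop:cauchy}, with $t^*=\infty$. By interpolation, $\|g(t)-\mu\|_{L^\infty_l}\to0$ for every $l$.

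Given $\delta'>0$, choose $t_1\ge3$ such that $\|g-\mu\|_{L^\infty_{3k}}\le\delta'$ on $[t_1-2,t_1]$. With $\tau=t_1$, the right-hand side of \eqref{eq:stab} tends to $0$ as $\Phi\to\infty$. A continuity argument shows that, for $\Phi$ large, $t^*>t_1$ and $\|f-g\|_{L^\infty_{3k}}\le\delta'$ on $[0,t_1]$. For $\delta'$ small, we obtain the first estimate and
$$
f(t_1)-\mu\le\min\Big(\frac\delta2(1+|v|^3)^{-k},\ C_1e^{-|v|^2}\Big),
$$
with $C_1$ independent of $\Phi$. Outside a ball independent of $\gamma\le\frac1{100}$, the second term of the minimum gives the last estimate. Inside this ball the first term does, once $\gamma$ is small.
\end{proof}

\section{From finite times to all times}\label{sec:unif}

Fix a radial function $\chi_1\in C_c^\infty(B_1)$ with $0\le\chi_1\le1$ and $\chi_1=1$ on $B_{1/2}$. We define the truncated density, mass and temperature by
$$
g=\chi_1(v/\sqrt\Phi)^4f,\qquad n=\int g,\qquad 3n\theta=\int|v|^2g .
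$$
By \eqref{eq:NT} and Chebyshev's inequality, $0.9\le n\le1$ and $\theta\le2$ for $\Phi$ large.

{\it From now on, and until Section~\ref{ss:end}, we put $\xi:=\Phi/\theta$.} Thus $\xi\ge\Phi/2$. We introduce the thermal variables
$$
y=\frac v{\sqrt\theta},\qquad\frac{ds}{dt}=\frac n{\theta^{3/2}},\qquad F=\frac{\theta^{3/2}}nf,\qquad G=\frac{\theta^{3/2}}ng .
$$
Then $G=\chi F$ with $\chi(y)=\chi_1(y/\sqrt\xi)^4$, and $G$ has the same mass, momentum and energy as $\mu$. In $\Omega_\xi$ we have
\begin{equation}\label{eq:F}
\partial_sF=Q(F,F)+\Big(\frac{3\theta_s}{2\theta}-\frac{n_s}n\Big)F+\frac{\theta_s}{2\theta}\,y\cdot\nabla F .
\end{equation}

\begin{theo}\label{theo:unif}
Let $M\ge6$ and $\rho\ge1$. If $\Phi$ is large enough, then $t^*=\infty$, and for all $t\ge\Phi^2/2$,
\begin{gather}
0.99\,\bA\le A[F]\le1.01\,\bA,\qquad F\le e^{-3|y|^2/8}+e^{-10\xi}\jp y^{-M},\label{eq:U1}\\
\Big|\frac{n_s}n\Big|+\Big|\frac{\theta_s}\theta\Big|+\Big|\frac Nn-1\Big|+\Big|\frac T\theta-1\Big|+\|F-\mu\|_{L^1}+\|F-\mu\|_{L^\infty(B_\rho)}\le\xi^{-M}.\label{eq:U2}
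\end{gather}
\end{theo}

The proof is a continuity argument. By Lemma~\ref{lem:coef}, there is an absolute constant $\eta\in(0,1)$ such that $\|F-\mu\|_{L^\infty_6}\le\eta$ implies the first part of \eqref{eq:U1}. We take $k\ge20$, to be fixed in terms of $M$, and set
$$
\kappa=\frac{k-5}2,\qquad \ell=\frac\kappa2 .
$$
The other parameters are chosen in the following order: $r_0$ large, $\tau$ large, $\delta$ small, then $t_1$ and $\gamma$ as given by Theorem~\ref{theo:entry}, and finally $\Phi$ large. We normalize $s(t_1)=0$.

On $[t_1-2,t_1]$, Theorem~\ref{theo:entry} shows that $|n-1|+|\theta-1|+\|F-\mu\|_{L^\infty_k}\le C(\delta+\Phi^{-1})$. In particular this interval contains the times $s\in[-1,0]$. We now work on an interval $[t_1-2,\bar t\,]$, with $t_1\le\bar t<t^*$, on which
\begin{equation}\label{eq:boot}
\|F-\mu\|_{L^\infty_k}\le\eta .
\end{equation}
In Sections \ref{ss:bulk} and \ref{ss:tail}, the constants $C,c$ depend only on $k$.

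\subsection{Uniform control of the bulk}\label{ss:bulk}
Let $H=\int G\log(G/\mu)$ and $D(G)=-\int Q(G,G)\log G$.

\begin{lem}\label{lem:ent}
Under \eqref{eq:boot},
\begin{equation}\label{eq:mod}
\Big|\frac{n_s}n\Big|+\Big|\frac{\theta_s}\theta\Big|+\Big|\frac Nn-1\Big|+\Big|\frac T\theta-1\Big|\le C\xi^{-\kappa},
\end{equation}
and $H_s\le-D(G)+C\xi^{-\kappa}$.
\end{lem}

\begin{proof}
The function $h=F-G\ge0$ is supported in $|y|\ge\sqrt\xi/2$, so that
$$
\|h\|_{L^\infty}+\int\jp y^2h\le C\xi^{-\kappa}.
$$
This bounds the last two terms in \eqref{eq:mod}.

Up to the scaling factor, $\partial_tg$ is equal to $\chi Q(F,F)=Q(G,G)+\RR$, where
$$
\RR=Q(h,G)-2A[F]\nabla\chi\cdot\nabla F-F\,A[F]:\nabla^2\chi .
$$
Let $M_g$ be the Maxwellian with the same moments as $g$, so that $nH=\int g\log(g/M_g)$. Since $\partial_t\log M_g$ is a combination of $1$ and $|v|^2$, we have $\int g\,\partial_t\log M_g=dn/dt$. With $\Lambda=\log(G/\mu)$, we obtain
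$$
\frac{n_s}n=\int\RR,\qquad\frac{(n\theta)_s}{n\theta}=\frac13\int|y|^2\RR,\qquad\frac{(nH)_s}n=-D(G)+\int\RR\Lambda .
$$
These computations are justified because $F$ is positive and $C^2$ on the support of $\chi$. As $H\le C$, it remains to bound the three integrals.

For $\varphi=1$ or $|y|^2$, Lemma~\ref{lem:coef} gives
$$
\Big|\int Q(h,G)\varphi\Big|=\Big|\int G\big(A[h]:\nabla^2\varphi+2b[h]\cdot\nabla\varphi\big)\Big|\le C\xi^{-\kappa}.
$$
Since $A[h]\ge0$ and $\nabla\cdot b[h]=-8\pi h$, we also have
$$
\int Q(h,G)\log G\le8\pi\int hG\le C\xi^{-\kappa}.
$$
The other two terms of $\RR$ are supported in the shell $\sqrt\xi/2\le|y|\le\sqrt\xi$. We remove the derivative from $F$ by one integration by parts. Against $\Lambda$, this uses the identity
$$
\Lambda\nabla F=\nabla\big(F(\Lambda-1)\big)-F\Big(\frac{\nabla\chi}\chi+y\Big).
$$
The functions $A[F]$, $b[F]$, $|\nabla\chi|^2/\chi$ and $(|\nabla\chi|+|\nabla^2\chi|)(1+|\log\chi|)$ are bounded. Each contribution is thus at most $C\int F(\xi+|\log F|)$, the integral being taken over the shell. By \eqref{eq:boot}, this is at most $C\xi^{(5-k)/2}$.
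\end{proof}

We recall \cite[Theorem~1]{CDH}: if $G\ge0$ has the mass, momentum and energy of $\mu$, and $\int G\log G\le\bar H$, then
$$
D(G)\ge\frac{c(\bar H)}{\int\jp y^5G}\ I(G),\qquad I(G):=\int\jp y^{-3}\Big|\frac{\nabla G}G+y\Big|^2G .
$$

\begin{lem}\label{lem:bulk}
Assume \eqref{eq:boot} and put $\omega(s)=(\tau+s)^{-\ell}+\xi^{-\ell}$. There is $\alpha_1>0$, independent of $k$, such that for $s\ge0$, for any fixed $\rho$ and for $\Phi$ large,
\begin{equation}\label{eq:bulk}
\|F-\mu\|_{L^1}\le C\omega^{1/2},\qquad\|F-\mu\|_{L^\infty(B_\rho)}\le C_\rho\,\omega^{\alpha_1}.
\end{equation}
\end{lem}

\begin{proof}
For $L\ge1$, let $G_L=\chi_1(y/L)^2G$. The Gaussian logarithmic Sobolev inequality \cite{Gr} gives
$$
\int G_L\log\frac{G_L}{\mu\int G_L}\le2\int\big|\nabla\sqrt{G_L/\mu}\,\big|^2\mu\le CL^3I(G)+CL^{-2\kappa}.
$$
By \eqref{eq:boot}, the left-hand side differs from $H$ by $O(L^{-2\kappa})$. Taking $L^{-2\kappa}$ equal to a small multiple of $H$, we get $I(G)\ge cH^{1+3/(2\kappa)}$. Therefore
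$$
H_s\le-cH^{1+3/(2\kappa)}+C\xi^{-\kappa}.
$$
On the other hand,
$$
\omega^{1+3/(2\kappa)}\ge(\tau+s)^{-\ell-3/4}+\xi^{-\ell-3/4},\qquad
-\omega_s\le\ell(\tau+s)^{-\ell-1}+C\xi^{-\ell-\kappa}.
$$
Since $\kappa>\ell+3/4$, the function $\omega$ is a strict supersolution when $\tau$ and $\Phi$ are large. By dominated convergence, $H(0)\le\tau^{-\ell}$ when $\delta$ is small and $\Phi$ is large. Hence $H\le\omega$, and Pinsker's inequality gives the first estimate.

Lemma~\ref{lem:reg}(a) applies to \eqref{eq:F} on $[s-1,s]\times B_{\rho+2}$, with an absolute constant $K$. It bounds $F$ in $C^\alpha(B_{\rho+1})$, with $\alpha$ independent of $k$. Interpolation with the first estimate gives the second one.
\end{proof}

\subsection{Uniform control of the tail}\label{ss:tail}
We return to the original variables and define, for $t\ge t_1$,
$$
S=\Big(\frac1{1+t-t_1}+\frac1{\xi^2}\Big)^{-1},\qquad\Theta=S+|v|^3,
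$$
$$
W_1=n\theta^{-3/2}e^{-3|y|^2/8},\qquad W_2=\delta\,\Theta^{-k}e^{-\gamma\Theta^{2/3}}.
$$
Since $\theta^{-1}\le\xi$, estimate \eqref{eq:mod} gives $|d\xi^2/dt|\le C\xi^{7/2-\kappa}\le1$, and likewise $|d\theta^{-1}/dt|\le1$. Consequently,
\begin{equation}\label{eq:S}
\frac{dS}{dt}\le2,\qquad\frac12\le S\le\xi^2,\qquad\frac1\theta\le\min\big(\xi^2,\,2+t-t_1\big)\le4S .
\end{equation}

\begin{lem}\label{lem:tail}
Under \eqref{eq:boot}, we have $f<W_1+W_2$ on $[t_1,\bar t\,]\times\R^3$.
\end{lem}

\begin{proof}
Let $P=\partial_t-A[f]:\nabla^2$, so that $Pf=8\pi f^2$. Denote by $A_\parallel$ the radial diagonal entry of $A[f]$, and let $A_\perp={\rm tr}\,A[f]-A_\parallel$. We choose $r_0\ge10\sqrt{k+1}$ so large that, for $|y|\ge r_0$,
$$
A_\parallel\le\frac{2.1\,n\theta}{|v|^3},\qquad A_\perp\ge\frac{1.9\,n}{|v|},\qquad16\pi e^{-3|y|^2/8}\le\frac{0.04}{|y|},
$$
\begin{equation}\label{eq:r0}
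\jp y^k\big(e^{-3|y|^2/8}+\mu(y)\big)\le\eta/4 .
\end{equation}
The first two inequalities come from \eqref{eq:eigen} and \eqref{eq:boot}. In Steps 1 and 2 we assume $|y|\ge r_0$.

\smallskip\noindent{\it Step 1.} Write $W_2=e^{-\phi(\Theta)}$. Then $\phi'=k\Theta^{-1}+\frac23\gamma\Theta^{-1/3}$ and $0\le-\phi''\le\phi'/\Theta$. By \eqref{eq:S},
$$
\frac{PW_2}{W_2}\ge\phi'\Big[-2+5.7\,n-18.9\,n\theta|v|\Big(\phi'+\frac1\Theta\Big)\Big].
$$
Moreover $\theta|v|(\phi'+\Theta^{-1})\le(k+1)|y|^{-2}+2\gamma\le0.03$, so the bracket is at least $2$. For $\delta$ small we have $16\pi W_2\le\phi'$, and thus
$$
PW_2-16\pi W_2^2\ge\phi'W_2\ge\delta\,\Theta^{-k-1}e^{-\gamma\Theta^{2/3}}>0 .
$$
If $|y|\ge\xi$, then $\Theta\le4|y|^3$, and the last quantity exceeds $e^{-|y|^2/4}$ for $\Phi$ large.

\smallskip\noindent{\it Step 2.} Since $1.9\cdot\frac34-2.1\cdot\frac9{16}>0.24$, estimate \eqref{eq:mod} gives
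$$
PW_1-16\pi W_1^2\ge n\theta^{-3/2}W_1\Big(\frac{0.2}{|y|}-C\xi^{-\kappa}|y|^2\Big).
$$
For $\Phi$ large, this is nonnegative if $|y|\le\xi$, and at least $-e^{-|y|^2/4}$ if $|y|\ge\xi$. Adding the two steps, we see that $W=W_1+W_2$ satisfies $PW>8\pi W^2$.

\smallskip\noindent{\it Step 3.} For $\tau$ and $\Phi$ large, \eqref{eq:bulk} gives
\begin{equation}\label{eq:core}
|F-\mu|\le\frac12\min\big(e^{-3r_0^2/8},\ \eta\jp{r_0}^{-k}\big)\quad\text{on }B_{r_0}.
\end{equation}
Hence $f<W_1$ for $|y|\le r_0$. At time $t_1$ we have $S\le1$ and $\mu(v)<W_1$, so $f<W$ by Theorem~\ref{theo:entry}. By Proposition~\ref{prop:cauchy}, $f/W\to0$ as $|v|\to\infty$, uniformly on $[t_1,\bar t\,]$.

A first contact point between $f$ and $W$ would therefore lie in $\Omega_\Phi\cap\{|y|>r_0\}$. At that point $PW\le Pf=8\pi W^2$, which contradicts Step 2.
\end{proof}

\subsection{Closing the estimates}

\begin{proof}[Proof of Theorem~\ref{theo:unif}]
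By \eqref{eq:S} we have $\jp y\le C\Theta$. Lemma~\ref{lem:tail} then yields
\begin{equation}\label{eq:tailF}
F\le e^{-3|y|^2/8}+C\delta\jp y^{-k}e^{-\gamma S^{2/3}} .
\end{equation}
Together with \eqref{eq:r0} and \eqref{eq:core}, this improves \eqref{eq:boot} to $\|F-\mu\|_{L^\infty_k}\le\eta/2$, for $\delta$ small. So \eqref{eq:boot} holds on $[t_1-2,t^*)$. By \eqref{eq:S}, $\|f\|_{L^\infty_6}$ is bounded on bounded time intervals, and thus $t^*=\infty$.

Now let $t\ge\Phi^2/2$. Since $|d\xi^2/dt|\le1$ and $\xi(t_1)\le2\Phi$, we have $\xi^2\le C(t-t_1)$. Therefore $S\ge c\xi^2$ and $s\ge c\xi^2$. In particular $\omega\le C\xi^{-\ell}$ and $\gamma S^{2/3}\ge11\xi$ for $\Phi$ large. We conclude from \eqref{eq:mod}, \eqref{eq:bulk} and \eqref{eq:tailF}, having fixed $k$ so that $\ell\min(\alpha_1,1/2)>M$.
\end{proof}

\section{From the hyperboloid to a paraboloid}\label{sec:lin}

In this section $\xi$ is a large parameter and velocities are denoted by $v$. We put
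$$
r=|v|,\qquad E=\frac{r^2}2,\qquad X=E-\xi,\qquad Y=\frac{|v_\perp|^2}2,\qquad\sigma=\frac YE,
$$
so that $\Omega_\xi=\{X<RY\}$. We consider the test particle operator
$$
\LL z:=\mu^{-1}Q(\mu,\mu z)=\mu^{-1}\nabla\cdot(\mu\bA\nabla z).
$$
By \eqref{eq:eigen}, in terms of $E$ and the angle, for $r\ge1$,
\begin{equation}\label{eq:L}
\frac r2\LL=\partial_E^2-\partial_E+\frac1{4E}\Big(1-\frac1{2E}\Big)\Delta_{\mathbb S^2},
\end{equation}
up to an operator whose coefficients are $O(e^{-E/4})$. We may thus fix an absolute constant $r_1\ge2$ such that, for $r\ge r_1$,
\begin{equation}\label{eq:super}
\big(\LL+32\pi e^{-0.7E}\big)E\le-\frac3{2r},\qquad\big(\LL+32\pi e^{-0.7E}\big)e^{E/2}\le-\frac{e^{E/2}}{3r}.
\end{equation}

Let $\psi_*$ be the solution of $\LL\psi_*=0$ in $U_*=\Omega_\xi\cap\{r>r_1,\ E<5\xi\}$ which equals $1$ on $\{r=r_1\}$ and $0$ on the rest of the boundary. Its flux density on $\partial\Omega_\xi$ is $j_*=-\mu\bA\nabla\psi_*\cdot\nu$. Let $\Gamma=\Gamma_1(E/\xi)$, where $\Gamma_1$ is a fixed smooth cutoff supported in $[1/4,3]$ and equal to $1$ on $[1/2,2]$.

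\begin{theo}\label{theo:lin}
Let $J_0=\sqrt{2/\pi}\;e^{-\xi}/(\GG\xi)$. As $\xi\to\infty$,
$$
\int_{\partial\Omega_\xi}\Gamma j_*=J_0\Big(1+\frac{c_1}\xi+O(\xi^{-2})\Big),\qquad
\int_{\partial\Omega_\xi}X\,\Gamma j_*=J_0\big(1+O(\xi^{-1})\big).
$$
\end{theo}

\subsection{The approximate solution}
We define parabolic coordinates $p,q\ge0$ by
$$
q-p=X-\eps,\qquad pq=Y .
$$
Since $\eps X-Y=(\eps-p)(q+\eps)$, the domain is exactly $\Omega_\xi=\{p>\eps\}$. Moreover,
$$
\partial_Xp=-\frac p{p+q},\qquad\partial_Yp=\frac1{p+q},\qquad dX\,dY=(p+q)\,dp\,dq .
$$
The function
$$
\psi:=1-\frac{\Ei(p)}{\Ei(\eps)}
$$
is smooth on $\overline{\Omega_\xi}$ and vanishes on the boundary. The derivatives of $1-\psi$ with respect to $(X,Y)$, of order $0$, $1$ and $2$, are $O(e^{-p})$. We shall use repeatedly that
\begin{equation}\label{eq:exp}
e^{-p}=e^{-\eps/2}\,e^{X/2}\,e^{-(p+q)/2}.
\end{equation}

\begin{lem}\label{lem:approx}
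In $U_*$ we have $0\le1-\psi_*\le\min(1,e^{X/2})$ and
$$
|r\LL\psi|\le C\xi^{-1}(1+p+q)^5e^{-p},\qquad|\psi_*-\psi|\le C\xi^{-1}e^{X/2}.
$$
\end{lem}

\begin{proof}
On functions of $(X,Y)$, the right-hand side of \eqref{eq:L} reads
$$
\partial_X^2+2\sigma\partial_X\partial_Y+\sigma^2\partial_Y^2-\partial_X-\sigma\partial_Y
+\Big(1-\frac1{2E}\Big)\Big[(1-\sigma)Y\partial_Y^2+\Big(1-\frac{3\sigma}2\Big)\partial_Y\Big].
$$
Its coefficients differ from those of
$$
\MM:=\partial_X^2-\partial_X+Y\partial_Y^2+\partial_Y
$$
by $O((1+Y)^2/E)$, and $1/E\le(1+|X|)/\xi$. For a function of $p$ alone,
$$
\MM z(p)=\frac{pz''+(1+p)z'}{p+q},
$$
so that $\MM\psi=0$. This proves the bound on $\LL\psi$.

By \eqref{eq:exp}, it follows that $|r\LL\psi|\le C\xi^{-1}e^{X/2}$. On the other hand, $r\LL e^{X/2}\le-e^{X/2}/3$ by \eqref{eq:super}. On $\partial U_*$ we have $1-\psi_*\le e^{X/2}$. We also have $|\psi_*-\psi|\le C\xi^{-1}e^{X/2}$ there: the difference vanishes on $\partial\Omega_\xi$, it is $O(e^X)$ on the inner sphere, and it is at most $1$ on the outer sphere. The maximum principle gives the remaining estimates.
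\end{proof}

\subsection{Computation of the flux}

\begin{proof}[Proof of Theorem~\ref{theo:lin}]
\noindent{\it Step 1: Green's formula.} Let $\varphi=1$ or $\varphi=X$, and let $\zeta=\varphi\Gamma(1-\psi)$. We multiply $\LL\psi_*=0$ by $\mu\zeta$ and integrate. Since $\psi_*-\psi=0$ on $\partial\Omega_\xi$, we get
\begin{equation}\label{eq:green}
\int_{\partial\Omega_\xi}\varphi\,\Gamma j_*=-\int_{U_*}\mu\bA\nabla\zeta\cdot\nabla\psi+\int_{U_*}\mu(\psi_*-\psi)\LL\zeta .
\end{equation}
By Lemma~\ref{lem:approx} and \eqref{eq:exp}, both integrands are $O(\xi^Ce^{-\xi-(p+q)/2})$. We may therefore restrict the integrals to $p+q\le\xi^{1/4}$. In this region $\Gamma=1$ and $\sigma=O(\xi^{-1/2})$, and the exponentially small terms in \eqref{eq:eigen} are negligible.

Counting both ends of the mirror, and integrating functions of $(X,Y)$,
$$
\frac2r\,\mu\,dv=\sqrt{\frac2\pi}\;\frac{e^{-\xi-\eps}\,e^{p-q}}{E\sqrt{1-\sigma}}\,(p+q)\,dp\,dq .
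$$
By Lemma~\ref{lem:approx}, the last integral in \eqref{eq:green} is then $O(J_0\xi^{-2})$ for $\varphi=1$. For $\varphi=X$ we have $|r\LL\zeta|\le C(1+p+q)^Ce^{-p}$, and it is $O(J_0\xi^{-1})$. To compute the other integral we use
$$
\frac r2\bA\nabla z\cdot\nabla\tilde z=(z_X+\sigma z_Y)(\tilde z_X+\sigma\tilde z_Y)+\Big(1-\frac1{2E}\Big)(1-\sigma)\,Yz_Y\tilde z_Y .
$$

\smallskip\noindent{\it Step 2: the case $\varphi=1$.} The first term on the right of \eqref{eq:green} is
$$
\sqrt{\frac2\pi}\,\frac{e^{-\xi-\eps}}{\Ei(\eps)^2}\iint\frac{e^{-p-q}}{p^2}\,
\frac{(p-\sigma)^2+(1-\frac1{2E})(1-\sigma)pq}{(p+q)\,E\sqrt{1-\sigma}}\,dp\,dq .
$$
We insert $E=\xi+q-p+\eps$ and $\sigma=pq/E$, and expand. The remainder is $\xi^{-2}$ times a polynomial in $(p,q)$, relative to the leading term. Extending the integral again to all $p>\eps$, $q>0$, we obtain
$$
\frac{J_0}{\Ei(\eps)}\int_\eps^\infty\!\!\int_0^\infty\frac{e^{-p-q}}p\Big(1+\frac{\Xi(p,q)}\xi\Big)dq\,dp+O(J_0\xi^{-2}),
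$$
where
$$
\Xi=p-q-\eps+\frac{pq}2-\frac{2pq+q/2+pq^2}{p+q}.
$$
The leading term equals $J_0$. Since $\int_0^\infty e^{-q}(p+q)^{-1}dq=e^p\Ei(p)$,
$$
\int_0^\infty\Xi\,e^{-q}dq=-\frac32-\eps-\frac{3p}2+p^2+\Big(\frac p2+2p^2-p^3\Big)e^p\Ei(p).
$$
We integrate this against $e^{-p}/p$, using for $i=0,1,2$ the identity
\begin{equation}\label{eq:E1}
(i+1)\int_\eps^\infty p^i\,\Ei(p)\,dp=\int_\eps^\infty p^ie^{-p}dp-\eps^{i+1}\Ei(\eps).
\end{equation}
The result is
$$
\Big(-\frac32-\frac{3\eps}2-\eps^2+\frac{\eps^3}3\Big)\Ei(\eps)+\frac{1+4\eps-\eps^2}3\,e^{-\eps}=c_1\Ei(\eps).
$$

\smallskip\noindent{\it Step 3: the case $\varphi=X$.} Now $-\nabla\zeta=X\nabla\psi-(1-\psi)\nabla X$. Up to $O(J_0\xi^{-1})$, the first term on the right of \eqref{eq:green} is
$$
\frac{J_0}{\Ei(\eps)}\int_\eps^\infty\!\!\int_0^\infty e^{-q}\Big[(q-p+\eps)\frac{e^{-p}}p+\Ei(p)\Big]dq\,dp .
$$
This equals $J_0$, by \eqref{eq:E1} with $i=0$.
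\end{proof}

\section{From the linear to the nonlinear flux}\label{sec:flux}

We fix a time $t_0\ge\Phi^2$. In this section $n$, $\theta$ and $\xi$ denote the values at $t_0$ of the quantities of Section~\ref{sec:unif}, and we freeze the thermal variables:
$$
F(s,v):=\frac{\theta^{3/2}}n\,f\Big(t_0+\frac{\theta^{3/2}}n\,s,\ \sqrt\theta\,v\Big),\qquad-s_0\le s\le0,\quad s_0:=1+12\,\xi^{3/2}.
$$
Then $F$ solves \eqref{eq:main} in the fixed domain $\Omega_\xi$. We use the notation of Section~\ref{sec:lin}, and we let $j=-A[F]\nabla F\cdot\nu$ at time $s=0$.

\begin{theo}\label{theo:flux}
If $\Phi$ is large enough, independently of $t_0$, then for $\varphi=1$ and $\varphi=X$,
$$
\int_{\partial\Omega_\xi}\varphi\,j=\int_{\partial\Omega_\xi}\varphi\,\Gamma j_*+O(e^{-\xi}\xi^{-3}).
$$
\end{theo}

We apply Theorem~\ref{theo:unif} with $\rho=2r_1$ and with $M$ large, to be chosen. In the original time, our interval has length $O(\Phi^{3/2})$, so it lies in $\{t\ge\Phi^2/2\}$. By \eqref{eq:U2}, the truncated mass and temperature vary on it by factors $1+O(\xi^{2-M})$. Setting $h=F-\mu$, we deduce from \eqref{eq:U1} and \eqref{eq:U2} that, for $-s_0\le s\le0$,
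\begin{gather}
\tfrac12\bA\le A[F]\le2\bA,\qquad F\le2e^{-0.7E}+2e^{-9\xi}\jp v^{-M},\label{eq:W1}\\
\|h\|_{L^1}+\|h\|_{L^\infty(B_{r_1})}\le C\xi^{2-M},\qquad|A[h]|\le C\xi^{-2(M-2)/3}.\label{eq:W2}
\end{gather}
The last bound comes from Lemma~\ref{lem:coef}.

Let $U=\Omega_\xi\cap\{r>r_1,\ E<4\xi\}$. In $U$ we have $F\le4e^{-0.7E}$ and $r\le3\sqrt\xi$. Below, $m$ denotes exponents coming from Lemma~\ref{lem:reg}, which do not depend on $M$. By part (c) of that lemma, and by the Schauder estimate near the inner sphere,
\begin{equation}\label{eq:psiC2}
|\nabla\psi_*|+|\nabla^2\psi_*|\le C\xi^m\quad\text{in }U .
\end{equation}

\subsection{Comparison with the linear problem}
Let $z=F/\mu-\psi_*$, and define the linear operator
$$
\LL_Fu:=\LL u+\mu^{-1}A[h]:\nabla^2(\mu u)+8\pi Fu .
$$
Its second order part is $A[F]:\nabla^2$.

\begin{lem}\label{lem:comp}
Let $M'\ge1$. If $M$, and then $\Phi$, are large enough, we have
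$$
|\partial_sz-\LL_Fz|\le\xi^{-M'-1},\qquad|z|\le C\xi^{-M'}(\xi+e^{X/2})\qquad\text{in }[-1,0]\times U .
$$
\end{lem}

\begin{proof}
Since $Q(F,F)=Q(\mu,F)+Q(h,F)$, the function $u=F/\mu$ solves $\partial_su=\LL_Fu-8\pi F$. Hence
$$
\partial_sz-\LL_Fz=\mu^{-1}A[h]:\nabla^2(\mu\psi_*)-8\pi F(1-\psi_*).
$$
The first term is controlled by \eqref{eq:W2} and \eqref{eq:psiC2}. The second one is $O(e^{-\xi/2})$ by Lemma~\ref{lem:approx}. This proves the first estimate, on the whole of $[-s_0,0]\times U$.

By \eqref{eq:super} and \eqref{eq:W2}, we have in $U$
$$
\LL_FE\le-\frac1{3\sqrt\xi},\qquad\LL_Fe^{E/2}\le-\lambda e^{E/2},\qquad\lambda:=\frac1{12\sqrt\xi}.
$$
Therefore the function
$$
Z=\xi^{-M'}\big(E+e^{X/2}\big)+C_0\,e^{E/2-\lambda(s+s_0)}
$$
satisfies $\partial_sZ-\LL_FZ\ge\xi^{-M'-1}$. We check that $|z|\le Z$ on the parabolic boundary, using $|z|\le Ce^{0.3E}$.
\begin{itemize}
\item At $s=-s_0$, this holds for a large absolute constant $C_0$.
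\item On $\partial\Omega_\xi$, we have $z=0$.
\item On $\{r=r_1\}$, we have $|z|\le C\xi^{2-M}$ by \eqref{eq:W2}.
\item On $\{E=4\xi\}$, we have $|z|\le Ce^{1.2\xi}\le\xi^{-M'}e^{1.5\xi}$.
\end{itemize}
The comparison principle gives $|z|\le Z$. For $s\ge-1$, the last term of $Z$ is at most $C_0e^{-\xi/2}e^{X/2}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:flux}]
We first consider the part of $\partial\Omega_\xi$ where $E\le3\xi$, whose area is $O(\xi)$. There $X\ge0$. The energy $E$ varies by $O(1)$ on the cylinders of Lemma~\ref{lem:reg}. Part (b) of that lemma and Lemma~\ref{lem:comp} thus give $|\nabla z|\le C\xi^{m-M'}e^{X/2}$. Since $F$ vanishes on the boundary,
$$
j-j_*=-\mu\,\big(A[F]\nabla z+A[h]\nabla\psi_*\big)\cdot\nu .
$$
We fix $M'$ large in terms of $m$, and then $M$. By \eqref{eq:W2} and \eqref{eq:psiC2}, we get $|j-j_*|\le Ce^{-\xi}\xi^{-5}$. Hence $\int\varphi\,\Gamma(j-j_*)=O(e^{-\xi}\xi^{-3})$.

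On $\partial\Omega_\xi$, the function $1-\Gamma$ is supported in $\{E\ge2\xi\}$. There we apply Lemma~\ref{lem:reg}(b) to $F$ itself. By \eqref{eq:W1},
$$
j\le C\jp v^m\big(e^{-0.7E}+e^{-9\xi}\jp v^{-M}\big).
$$
For $M>m+5$ this gives $\int|\varphi|\,|1-\Gamma|\,j=O(e^{-1.3\xi})$.
\end{proof}

\subsection{Loss rate and cooling}\label{ss:end}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Part (1) follows from Proposition~\ref{prop:cauchy}, Theorem~\ref{theo:unif} and \eqref{eq:NT}.

For part (2), we rescale \eqref{eq:balance}. At time $t_0$,
$$
-\frac{dN}{dt}=\frac{n^2}{\theta^{3/2}}\int_{\partial\Omega_\xi}j,\qquad
-\frac d{dt}\Big(\frac32NT\Big)=\frac{n^2}{\theta^{3/2}}\int_{\partial\Omega_\xi}(\Phi+\theta X)\,j .
$$
Theorems \ref{theo:lin} and \ref{theo:flux} give \eqref{eq:rate} and \eqref{eq:energy} with $(n,\theta)$ in place of $(N,T)$ on the right-hand sides. By \eqref{eq:U2}, replacing $(n,\theta)$ by $(N,T)$ changes $\xi$ by $O(\xi^{1-M})$. This is absorbed in the error terms, and part (2) is proved.

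For part (3), we return to the notation $\xi=\Phi/T$. By \eqref{eq:energy},
$$
\frac32N\frac{dT}{dt}=\Phi\,\big(1+O(\xi^{-1})\big)\frac{dN}{dt}.
$$
With \eqref{eq:rate}, we obtain for $t\ge\Phi^2$
$$
\frac{d\xi}{dt}=\frac23\sqrt{\frac2\pi}\,\frac N{\GG\,\Phi^{3/2}}\;\xi^{5/2}e^{-\xi}\big(1+O(\xi^{-1})\big).
$$
Since $\xi\ge\Phi$ is large and $N\ge1/2$, it follows that $\xi\to\infty$. Then
$$
\frac d{dt}\big(\xi^{-5/2}e^{\xi}\big)\longrightarrow\frac23\sqrt{\frac2\pi}\,\frac{N_\infty}{\GG\,\Phi^{3/2}}\qquad\text{as }t\to\infty .
$$
Integrating and taking logarithms gives the stated expansion.
\end{proof}

\end{document}
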